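\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{DEF}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Hom}{\mathtt{Hom}\,}
\newcommand{\Rec}{\mathrm{Recol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\N}{\mathcal{N}}

\title[Homotopy groups of Hom complexes and recoloring]{The homotopy groups of complexes of graph homomorphisms and the complexity of recoloring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a fixed graph $H$, the recoloring problem asks whether two given vertices of $\Hom(G,H)$ lie in the same connected component. We prove that this problem is PSPACE-complete as soon as one of the complexes $\Hom(T,H)$ has a nonzero homotopy group in some dimension $j\geq 2$. In particular, every two-dimensional hole makes recoloring hard, as Lee, Noel and Siggers predicted.

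Hardness persists if the recoloring may pass through any finite graph $H'$ in which the homotopy class survives. We also show that polynomial bounds for the diameters of the components of all $\Hom(G,H)$ force these components to be aspherical.
\end{abstract}

\maketitle

\section{Introduction}

The homomorphisms from a graph $G$ to a graph $H$ are the vertices of a cell complex $\Hom(G,H)$, see Definition~\ref{homdf}. Its higher homotopy groups obstruct graph colorings, as in Lov\'asz' proof of the Kneser Conjecture, \cite{Lov}, and in the work of Babson \& Kozlov, \cite{BK1,BK2}. Its connected components have a more direct meaning: moving along an edge of the complex recolors one vertex of $G$. The \emph{recoloring problem} $\Rec(H)$ is to decide, given $G$ and two homomorphisms $G\to H$, whether they lie in the same component.

\v{C}uki\'c \& Kozlov, \cite{CK}, enumerated the components of $\Hom(C_m,C_n)$, and found that each has the homotopy type of a point or of a circle. The latter statement was extended to all $\Hom(G,C_n)$, with $G$ connected, in \cite{FIKNS}. If $H$ has no 4-cycles, the components have the homotopy types of graphs, \cite{FKN,Mat}. So in all these cases the components are \emph{aspherical}, i.e., $\pi_j=0$ for $j\geq2$. For the same targets $\Rec(H)$ is solvable in polynomial time, \cite{CHJ,Wro}.

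In the opposite direction, PSPACE-completeness has been established family by family, with gadgets adapted to the target. The list includes $K_n$ for $n\geq4$, \cite{BC}, circular cliques $K_{p/q}$ for $p/q\geq 4$, \cite{BMMN}, odd wheels, \cite{BLMNS}, and certain quadrangulations and reflexive triangulations of the sphere, \cite{LNS}. Lee, Noel \& Siggers, \cite{LNS}, suggested that there is a topological reason: any two-dimensional hole in the clique complex of a reflexive graph should make recoloring hard.

The main result of this paper, Theorem~\ref{mainth}, confirms this for all finite graphs, with or without loops, and for homotopy in all dimensions $j\geq 2$:
\begin{center}
{\it if a component of some $\Hom(T,H)$ is not aspherical,\\ then $\Rec(H)$ is PSPACE-complete.}
\end{center}
Cycles show that dimension $1$ cannot be included, unless $\mathrm{P}=\mathrm{PSPACE}$.

The theorem is proved in a stronger form, with a gap. Let $H\to H'$ be a homomorphism which does not kill the homotopy class. Then it is PSPACE-hard to tell the pairs which are connected in $\Hom(G,H)$ from those which remain disconnected in $\Hom(G,H')$. It also has a consequence which needs no complexity assumption: a higher homotopy group forces components of diameter $2^{|V(G)|^\varepsilon}$. Hence the asphericity found in \cite{CK} is shared by every target with short recoloring sequences.

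Our proof combines Ramsey's theorem with the homotopy theory of walks. We take the graph of maps from a finely subdivided graph $D$ to a sphere. On a suitable part of it, a homomorphism to a finite graph cannot notice the speed at which the edges of $D$ are traversed. Forgetting the speed changes the topology drastically, since it makes loop spaces contractible, see Proposition~\ref{walks}. This lets us attach to the homomorphism a bounded number of ``charges'', sitting at vertices of $D$. During a recoloring the charges move along edges, and their sum is conserved.

Several ideas come from the theory of promise constraint satisfaction. Encoding by graphs of maps, and decoding by boundedly many homotopically essential coordinates, is the scheme of \cite{KOWZ,AFOTW}. Passing from bounded local lists to global solutions is in the spirit of \cite{BaKo}. Corollary~\ref{monoid} is a relative of the theorem of Larose \& Z\'adori on Taylor operations, \cite{LZ}.

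We claim no converse. Also, the conjecture formally stated in \cite{LNS} assumes only that $\Hom(S,H)$ is disconnected for a reflexive triangulation $S$ of the 2-sphere. We prove it whenever some map $S\to H$ is not null-homotopic, and say nothing about disconnectedness which has no topological cause.

\section{Basic notations and definitions}

Graphs are undirected and may have loops. They are finite, except for the graphs of walks in Section~\ref{secwalks}; the facts (F2)--(F5), Lemma~\ref{slide} and Corollary~\ref{monoid} apply to infinite graphs as well. We write $x\sim y$ for adjacency.\\
$\circ$ We put $[n]=\{1,\dots,n\}$.\\
$\circ$ A graph is \emph{reflexive} if each of its vertices has a loop.\\
$\circ$ In the product $G\times H$ we have $(x,y)\sim(x',y')$ if $x\sim x'$ and $y\sim y'$. Powers are taken with respect to this product.\\
$\circ$ $I_b$ is the reflexive path on $0,1,\dots,b$, and $C_b^\circ$ is obtained from it by identifying $b$ with $0$. A \emph{walk} of length $b$ in a reflexive graph $L$ is a homomorphism $I_b\to L$.\\
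$\circ$ If $c$ is a function from a finite set to an abelian group, and $q$ is a map defined on this set, then $q_*c(z')=\sum_{q(z)=z'}c(z)$. The function with value $\gamma$ at $z$, and $0$ elsewhere, is denoted by $\gamma\,\delta_z$.

\begin{DEF}\label{homdf}
The cells of $\Hom(G,H)$ correspond to the maps $\eta$, from $V(G)$ to nonempty subsets of $V(H)$, with $\eta(x)\times\eta(y)\subseteq E(H)$ for all $x\sim y$. They are ordered by pointwise inclusion.

We denote by $H^G$ the reflexive graph whose vertices are the homomorphisms $G\to H$, with $f\sim g$ if $f(x)\sim g(y)$ for all $x\sim y$.
\end{DEF}

Thus $f\sim g$ exactly when $f$ and $g$ lie in a common cell. Topological terms are applied to a reflexive graph $X$ through its clique complex $\Delta(X)$. We shall use the following standard facts, see \cite{BK1,Bjo,Doc}.

\begin{itemize}
\item[(F1)] $\Delta(H^T)\simeq\Hom(T,H)$, naturally in $H$. If $\Gamma$ is reflexive, then $H^{T\times\Gamma}=(H^T)^\Gamma$.
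\item[(F2)] Adjacent homomorphisms between reflexive graphs are homotopic, by the straight line homotopy. The projections give $\Delta(X\times Y)\simeq\Delta(X)\times\Delta(Y)$.
\item[(F3)] Two walks with the same ends are homotopic if and only if they are related by inserting and deleting repetitions, and by moves $(\dots,x,y,z,\dots)\leftrightarrow(\dots,x,x,z,\dots)$, where $\{x,y,z\}$ is a clique. The two walks in such a move are adjacent.
\item[(F4)] (Quillen) A simplicial map is a homotopy equivalence if the preimage of every closed simplex is contractible.
\end{itemize}

Let $X$ be a reflexive graph with a base vertex, and let $j\geq1$. A \emph{grid} of size $b$ in $X$ is a homomorphism $I_b^j\to X$ which sends the boundary to the base vertex. Every unit cube goes to a clique, so the multilinear extension of a grid represents an element of $\pi_j(X)$. Let $\Omega_bX$ be the subgraph of $X^{I_b^{j-1}}$ induced by the maps sending the boundary to the base vertex; for $j=1$ this is $X$. A grid is the same as a closed walk of length $b$ in $\Omega_bX$, based at the constant map.

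\begin{itemize}
\item[(F5)] Each element of $\pi_j(X)$ is represented by a grid of size $b$, for all large $b$. If the corresponding closed walk is null-homotopic in $\Omega_bX$, then the element is trivial.
\end{itemize}

The first statement is simplicial approximation: subdivide the cube until the small cubes around each grid point are mapped into the open star of one vertex. The second follows from (F3) and (F2).

Finally, we need the product form of Ramsey's theorem, see \cite{GRS}.

\begin{itemize}
\item[(F6)] For all $m,u,q,h$ there is $h'$ with the following property. Let $B_1,\dots,B_m$ be sets of size at least $h'$, and color with $q$ colors all tuples $(J_1,\dots,J_m)$ with $J_k\subseteq B_k$ and $|J_k|\leq u$. Then there are $B_k'\subseteq B_k$ of size $h$, within which the color depends only on $|J_1|,\dots,|J_m|$.
\end{itemize}

\section{Homomorphisms from powers of a cycle}

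In a power of a reflexive graph all coordinates may move at once. The next lemma uses this to go around a whole cycle in a single step.

\begin{lem}\label{slide}
Let $Z$ be a reflexive graph, let $b\geq3$, and let $g:(C_b^\circ)^b\to Z$ be a homomorphism such that $g(0,z)=g(z,0)$ for all $z\in(C_b^\circ)^{b-1}$. Then the closed walk $t\mapsto g(0,\dots,0,t)$ is null-homotopic.
\end{lem}

\begin{proof}
Regard $g$ as a map on the contractible graph $I_b^b$. Let $w$ be a walk in $I_b^{b-1}$ from $(0,\dots,0)$ to $(1,2,\dots,b-1)$. Follow $(0,w)$, then the edge
\[
(0,1,\dots,b-1)\sim(1,2,\dots,b),
\]
and then $(w,b)$ backwards. This walk leads from $(0,\dots,0,0)$ to $(0,\dots,0,b)$, so it is homotopic to the last axis. By the assumption, $g$ is constant on the middle edge, and maps the third part to the reverse of the image of the first part.
\end{proof}

\begin{cor}\label{monoid}
Let $M$ be a connected reflexive graph with a monoid structure, such that the multiplication $M\times M\to M$ is a graph homomorphism. Then $M$ is contractible.
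\end{cor}

\begin{proof}
Take the unit as the base vertex, and represent an element of $\pi_j(M)$ by a closed walk $\gamma$ in $\Omega_bM$, with $b\geq 3$. Multiplying pointwise, we get a homomorphism $g(z_1,\dots,z_b)=\gamma(z_1)\cdots\gamma(z_b)$ to $\Omega_bM$. Lemma~\ref{slide} applies, since $\gamma(0)$ is the unit. By (F5) all homotopy groups of $M$ vanish, and Whitehead's theorem finishes the proof.
\end{proof}

\begin{cor}\label{axes}
For every finite reflexive graph $X$, and all $j\geq 1$, $b\geq3$, there is a number $n_0$ with the following property. Let $s:I_b^j\to Q$ be a grid in a reflexive graph with base vertex $*$, and let $f:Q^{n_0}\to X$ be a homomorphism. Then at least one of the $n_0$ grids $f(*,\dots,*,s,*,\dots,*)$ is trivial in $\pi_j(X,f(*,\dots,*))$.
\end{cor}

\begin{proof}
Define a homomorphism $g:(C_b^\circ)^{n_0}\to\Omega_bX$ by
\[
g(z_1,\dots,z_{n_0})(u)=f\big(s(u,z_1),\dots,s(u,z_{n_0})\big),\qquad u\in I_b^{j-1}.
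\]
Color each $(b-1)$-subset of $[n_0]$ by the map $(C_b^\circ)^{b-1}\to\Omega_bX$ which is obtained from $g$ by setting all other coordinates to $0$. The number of colors is bounded in terms of $X$, $j$ and $b$. So, for large $n_0$, there is a $b$-subset whose $(b-1)$-subsets all have the same color. The restriction of $g$ to these $b$ coordinates satisfies the condition of Lemma~\ref{slide}, and we conclude by (F5).
\end{proof}

\section{The homotopy type of graphs of walks}\label{secwalks}

\begin{DEF}
Let $L$ be a reflexive graph. Two walks in $L$ are \emph{equivalent} if they coincide after consecutive repetitions are deleted. Two equivalence classes are \emph{adjacent} if they have representatives of the same length $\ell$ which are adjacent in $L^{I_\ell}$.

Let $\alpha,\omega:Y\to L$ be homomorphisms of reflexive graphs. The vertices of $\W(\alpha,\omega)$ are the pairs $(y,w)$, where $y\in V(Y)$ and $w$ is a class of walks from $\alpha(y)$ to $\omega(y)$. Two pairs are adjacent if they are adjacent in both entries.
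\end{DEF}

For ordinary path spaces, the projection to $Y$ would have the loop space of $L$ as its fiber. Here the fiber disappears.

\begin{prop}\label{walks}
If $L$ is connected and simply connected, then the projection $\W(\alpha,\omega)\to Y$ is a homotopy equivalence.
\end{prop}

\begin{proof}
For $a,a'\in V(L)$ let $W_{a,a'}$ be the graph of classes of walks from $a$ to $a'$. It is nonempty, and by (F3) it is connected. Concatenation is a graph homomorphism $W_{a,a'}\times W_{a',a''}\to W_{a,a''}$. Hence $W_{a,a}$ is contractible by Corollary~\ref{monoid}.

Let $u$ be a walk from $a'$ to $a$, and let $\bar u$ be its reverse. The classes of $u\bar u$ and $\bar uu$ are joined to the constant walks by paths in $W_{a',a'}$ and $W_{a,a}$. By (F2), appending $u$ and appending $\bar u$ are therefore homotopy inverse maps. So $W_{a,a'}$ is contractible as well.

Now let $W_Q$ be the preimage of a clique $Q$ of $Y$. Choose $y_0\in Q$, and put $a=\alpha(y_0)$, $a'=\omega(y_0)$. Define $\rho:W_Q\to W_Q$ by $\rho(y,w)=(y_0,awa')$, where one vertex is added at each end of $w$. Suppose that $(y,w)\sim(y',w')$, with $w,w'$ adjacent walks of the same length. Then $awa'$ is adjacent to $aw'a'$, and also to the walk obtained from $w'$ by repeating its first and its last vertex. Thus $\rho$ is a homomorphism adjacent to the identity. It retracts $W_Q$ onto a copy of $W_{a,a'}$. Hence $W_Q$ is contractible, and (F4) applies.
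\end{proof}

From now on we fix $j\geq2$ and a reflexive graph $K$, with a base vertex $o$, such that $\Delta(K)$ is a $j$-dimensional sphere. We also fix a generator of $\pi_j(K)$.

A \emph{digraph} $D$ is a finite directed graph without loops, with the set of arcs $A(D)$. A \emph{morphism} of digraphs sends vertices to vertices, and it either maps an arc to an arc, preserving the direction, or collapses it to a vertex. Let $D^{(\ell)}$ be obtained by replacing each arc with a directed path of length $\ell\geq1$. A morphism $D\to D'$ induces a morphism $D^{(\ell)}\to D'^{(\ell)}$, and $(D^{(m)})^{(\ell)}=D^{(m\ell)}$. When we speak of homomorphisms from a digraph to $K$, we forget the directions and add all loops.

\begin{DEF}
We put $\W(D)=\W(\alpha,\omega)$, where $\alpha,\omega:K^{V(D)}\to K^{A(D)}$ record the values at the tails and at the heads of the arcs. The base vertex $*$ of $\W(D)$ has all its values equal to $o$.
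\end{DEF}

A homomorphism $\varphi:D^{(\ell)}\to K$ is the same as a vertex $y$ of $K^{V(D)}$ together with a walk of length $\ell$ from $\alpha(y)$ to $\omega(y)$. So it represents a vertex $[\varphi]$ of $\W(D)$. Two vertices are adjacent if and only if they have adjacent representatives in some $K^{D^{(\ell)}}$. Let $\W_\Lambda(D)$ be the finite subgraph induced by the vertices which have a representative with $\ell\leq\Lambda$. A morphism $q:D\to D'$ gives, by composition, a homomorphism $q^*:\W(D')\to\W(D)$, which maps $\W_\Lambda(D')$ to $\W_\Lambda(D)$.

\begin{rem}
Every representative of a vertex arises from the shortest one by inserting repetitions. Adjacent vertices of $\W_\Lambda(D)$ have adjacent representatives with $\ell\leq2\Lambda$, since we may delete the steps at which neither of the two walks moves.
\end{rem}

The graph $K^{A(D)}$ is simply connected, because $j\geq2$. So Proposition~\ref{walks} gives
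\begin{equation}\label{pij}
\pi_j(\W(D))\cong\pi_j(K^{V(D)})=\mathbb{Z}^{V(D)}.
\end{equation}

\section{Charges}

For $V\subseteq\{0,1\}^S$, let $D_V$ be the digraph on $V$ whose arcs change one coordinate from $0$ to $1$. The vertices of $D_V^{(m)}$ can be described in the following way. For $z\in\{0,\dots,m\}^S$ and $k\in[m]$, define the $k$-th \emph{column} of $z$ to be the vector in $\{0,1\}^S$ which has $1$ at the coordinates $v$ with $z_v\geq k$. Then $z$ is a vertex of $D_V^{(m)}$ if and only if at most one of its coordinates lies outside $\{0,m\}$, and all its columns belong to $V$. The arcs raise one coordinate by $1$. In particular $D_V^{(m)}$ is bipartite.

Let $\mathcal{D}_r$ be the family of all $D_V^{(m)}$ with $|S|\leq r$ and $m\leq r$. It is finite up to isomorphism.

\begin{lem}\label{charge}
Let $X$ be a finite reflexive graph. There is a number $C\geq 1$, depending only on $K$ and $X$, such that for every $r$ the following holds for some $\Lambda$. To each $D\in\mathcal{D}_r$ and each homomorphism $\nu:\W_\Lambda(D)\to X$ one can assign a function
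\[
c_\nu:V(D)\to\pi_j(X,\nu(*)),
\]
the \emph{charge} of $\nu$, so that:
\begin{enumerate}
\item[(a)] $|\supp c_\nu|\leq C$;
\item[(b)] $c_{\nu\circ q^*}=q_*c_\nu$, for every morphism $q:D\to D'$ with $D'\in\mathcal{D}_r$;
\item[(c)] if $\nu\sim\nu'$, then $c_\nu=c_{\nu'}$, where the groups are identified along the edge from $\nu(*)$ to $\nu'(*)$;
\item[(d)] if $\nu([\varphi])=\lambda(\varphi(z))$, for a vertex $z$ of $D$ and a homomorphism $\lambda:K\to X$, then $c_\nu=[\lambda]\,\delta_z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P$ be the graph of classes of walks in $K$ which start at $o$. By Proposition~\ref{walks}, with $Y=L=K$, the endpoint map $P\to K$ is a homotopy equivalence. Choose a grid $s:I_b^j\to P$, with $b\geq3$, based at the constant walk, which is mapped to the generator of $\pi_j(K)$. Let $Q$ be the subgraph induced by its image. Take $n_0$ from Corollary~\ref{axes}, and put $C=2n_0$. These choices do not depend on $r$.

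For distinct and pairwise nonadjacent vertices $z_1,\dots,z_n$ of a digraph $D$ we define
\[
\beta_{z_1,\dots,z_n}:P^n\to\W(D)
\]
as follows. Given $w_1,\dots,w_n$, assign the endpoint of $w_i$ to $z_i$, and assign $o$ to all other vertices. The walk in $K^{A(D)}$ has $2n$ consecutive parts. In part $2i-1$ the arcs leaving $z_i$ run through $w_i$ backwards. In part $2i$ the arcs entering $z_i$ run through $w_i$ forwards. In each part the remaining arcs keep their values. Every arc moves in at most one part, so this walk leads from the values at the tails to the values at the heads. Adjacent representatives of the $w_i$ give adjacent walks, hence $\beta_{z_1,\dots,z_n}$ is a homomorphism. Its restriction to the $i$-th axis is $\beta_{z_i}$.

Put $s_z=\beta_z\circ s$. Under \eqref{pij}, the class $[s_z]$ is the basis vector indexed by $z$. Consequently, for every morphism $q:D\to D'$ and every $z'\in V(D')$,
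\begin{equation}\label{natural}
[q^*\circ s_{z'}]=\sum_{q(z)=z'}[s_z]\qquad\text{in }\pi_j(\W(D)).
\end{equation}
For $D,D'\in\mathcal{D}_r$ these are, up to isomorphism, finitely many identities, and each of them holds in a finite subcomplex. Choose $\Lambda$ so large that all $s_z$, and the images of $Q^{n_0}$ under all $\beta_{z_1,\dots,z_{n_0}}$, lie in $\W_\Lambda(D)$, and that the identities \eqref{natural} hold in $\pi_j(\W_\Lambda(D))$. Define
\[
c_\nu(z)=[\nu\circ s_z].
\]

Now (b) follows from \eqref{natural}, (c) from (F2), and (d) from the definition of $s_z$. Suppose that (a) fails. Since $D$ is bipartite, $\supp c_\nu$ then contains pairwise nonadjacent vertices $z_1,\dots,z_{n_0}$. The restriction of $\nu\circ\beta_{z_1,\dots,z_{n_0}}$ to $Q^{n_0}$ contradicts Corollary~\ref{axes}.
\end{proof}

\section{The complexity of recoloring}

The \emph{solution graph} of a Boolean formula has the satisfying assignments as its vertices, two of them being joined if they differ in one variable. We reduce from the following result of Gopalan, Kolaitis, Maneva \& Papadimitriou.

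\begin{prop}\label{sat}
It is PSPACE-complete to decide whether two given solutions of a 3-CNF formula lie in the same component of its solution graph. Moreover, there are 3-CNF formulas in $n$ variables which have two solutions at a finite distance $2^{\Omega(\sqrt n)}$.
\end{prop}

The proofs can be found in \cite{GKMP}.

\begin{thm}\label{mainth}
Let $\theta:H\to H'$ be a homomorphism of finite graphs. Assume that, for some finite graph $T$, some base point, and some $j\geq2$, the induced map
\[
\pi_j(\Hom(T,H))\to\pi_j(\Hom(T,H'))
\]
is not zero. Then there are a constant $C$ and a polynomial time algorithm with the following property. Given a 3-CNF formula $\Phi$ with two solutions $x$ and $y$, it constructs a graph $G=T\times\Gamma$, with $\Gamma$ reflexive, and homomorphisms $f,g:G\to H$, such that:
\begin{enumerate}
\item if $x$ and $y$ are connected in the solution graph, then $f$ and $g$ lie in the same component of $\Hom(G,H)$;
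\item if $\theta f$ and $\theta g$ are joined by a path with $d$ edges in $\Hom(G,H')$, then $x$ and $y$ are at distance at most $Cd$ in the solution graph.
\end{enumerate}
In particular, it is PSPACE-hard to distinguish the pairs $f,g$ which are connected in $\Hom(G,H)$ from those whose images are not connected in $\Hom(G,H')$.
\end{thm}

\begin{proof}
Put $X=(H')^T$. By (F1) and simplicial approximation on a barycentrically subdivided sphere, there are a graph $K$ as in Section~\ref{secwalks} and a homomorphism $\kappa:K\to H^T$, whose composite $\lambda:K\to X$ with $\theta$ satisfies $[\lambda]\neq0$ in $\pi_j(X)$. Take $C$ from Lemma~\ref{charge}, and put
\[
r_i=4^{i+1}C\quad(0\leq i\leq 2C+2),\qquad r=r_{2C+2}.
\]
For this $r$ take $\Lambda$ from Lemma~\ref{charge}. One more constant $N$ will be fixed after Claim~1. None of these numbers depends on $\Phi$.

\medskip
\noindent{\it The construction.} Let $[n]$ be the set of variables. For $S\subseteq[n]$, let $V_S\subseteq\{0,1\}^S$ consist of the assignments which satisfy every clause whose variables all lie in $S$. We write $D_S$ for $D_{V_S}$. Thus $D_{[n]}$ is the solution graph, with its edges directed. For $S\subseteq S'$, restriction of coordinates is a morphism $D_{S'}\to D_S$.

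Take the disjoint union of the graphs $K^{D_S^{(N)}}$ over all $S$ with $|S|\leq r$. Whenever $S\subseteq S'$, identify each $\varphi:D_S^{(N)}\to K$ with its composite with the restriction $D_{S'}^{(N)}\to D_S^{(N)}$. Let $\Gamma$ be the resulting reflexive graph. It has $O(n^r)$ vertices and can be computed in polynomial time. The constant maps with value $o$ become one vertex $*$. A homomorphism $\mu:\Gamma\to X$ is the same as a family of homomorphisms $\mu_S:K^{D_S^{(N)}}\to X$, compatible with the restrictions.

Each vertex $z$ of $D_{[n]}^{(N)}$ defines a homomorphism $\ev_z:\Gamma\to K$, by $\varphi\mapsto\varphi(z|_S)$. The solutions $x$ and $y$ are the vertices $Nx$ and $Ny$ of this subdivision. Let $f,g:T\times\Gamma\to H$ correspond to $\kappa\circ\ev_{Nx}$ and $\kappa\circ\ev_{Ny}$. If $z$ and $z'$ are joined by an arc, then $\ev_z\sim\ev_{z'}$. This proves (1).

\medskip
\noindent{\it Frames.} Let $\mu:\Gamma\to X$ be any homomorphism. For a nonempty $J\subseteq[N]$, let $p_J:D_S^{(N)}\to D_S^{(|J|)}$ be the morphism which applies $t\mapsto|J\cap[t]|$ to each coordinate. On every subdivided arc it collapses the steps whose numbers are not in $J$.

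A \emph{frame} for $\mu$ is a tuple $F=(S;B_1,\dots,B_m)$, with $|S|\leq r$ and $1\leq m\leq r$, such that:
\begin{itemize}
\item the \emph{blocks} $B_k\subseteq[N]$ have at least $2\Lambda$ elements, and $\max B_k<\min B_{k+1}$;
\item for all $\ell\leq2\Lambda$ and all homomorphisms $\varphi:D_S^{(m\ell)}\to K$, the value $\mu_S(\varphi\circ p_J)$ is the same for all sets $J$ which consist of $\ell$ elements from each block.
\end{itemize}
Here $\varphi$ represents a vertex $[\varphi]$ of $\W(D_S^{(m)})$. Deleting a repetition from $\varphi$, together with the corresponding element of $J$ in each block, does not change $\varphi\circ p_J$. So, by the remark in Section~\ref{secwalks}, the formula
\[
\nu_F([\varphi])=\mu_S(\varphi\circ p_J)
\]
defines a homomorphism $\nu_F:\W_\Lambda(D_S^{(m)})\to X$. We denote its charge by $c_F$. For all frames, the charges take values in the same group $\pi_j(X,\mu(*))$.

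A frame $F'=(S';B'_1,\dots,B'_{m'})$ \emph{refines} $F$ if $S\subseteq S'$, and each block of $F$ contains a block of $F'$. Choose such blocks $B'_{k_1}\subseteq B_1,\dots,B'_{k_m}\subseteq B_m$. They determine a \emph{projection} $q:D_{S'}^{(m')}\to D_S^{(m)}$, which keeps the columns $k_1,\dots,k_m$ and restricts them to $S$. In other words, it applies $t\mapsto|\{k_1,\dots,k_m\}\cap[t]|$ to the coordinates in $S$. The compatibility of $\mu_S$ with $\mu_{S'}$ gives $\nu_F=\nu_{F'}\circ q^*$. By Lemma~\ref{charge}(b),
\begin{equation}\label{push}
c_F=q_*c_{F'}.
\end{equation}

Given numbers $h_0\geq h_1\geq\dots\geq h_{2C+2}=2\Lambda$, we say that $F$ is of \emph{level} $i$ if $|S|\leq r_i$, $m\leq r_i$, and all blocks have at least $h_i$ elements. A frame of level $i$ is also of all higher levels.

\medskip
\noindent{\it Claim 1.} The numbers $h_i$ can be chosen, independently of $N$, $\Phi$ and $\mu$, so that any four frames of level $i\leq 2C+1$ have a common refinement of level $i+1$.

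\begin{proof}[Proof of Claim 1]
Suppose that $h_{i+1}$ has been chosen. Let $S$ be the union of the four sets of variables, so $|S|\leq r_{i+1}$. There are $m\leq r_{i+1}$ blocks in total.

If $h_i\geq ur_{i+1}$, we can choose $u$ elements from each block, so that the chosen sets lie in disjoint intervals. Indeed, scan $[N]$ from the left, until $u$ elements of some block have been seen. Assign them to this block, and continue from there with the other blocks. Each of these has lost at most $u$ elements.

For $\ell\leq 2\Lambda$, color a set $J$, consisting of $\ell$ elements from each chosen set, by the function $\varphi\mapsto\mu_S(\varphi\circ p_J)$ on the homomorphisms $D_S^{(m\ell)}\to K$. The number of colors is bounded in terms of $K$, $X$, $r$ and $\Lambda$. If $u$ is large, (F6) gives subsets of size $h_{i+1}$ which form a frame.
\end{proof}

We now fix $N$. Again by (F6), we can take it so large that, for any two homomorphisms $\mu,\mu':\Gamma\to X$ and any $S$ with $|S|\leq r_0$, some $(S;B)$ is a frame of level $0$ for both $\mu$ and $\mu'$.

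\medskip
\noindent{\it Claim 2.} If $F'$ refines $F$, then $|\supp c_{F'}|\geq|\supp c_F|$. In the case of equality, every projection restricts to a bijection $\supp c_{F'}\to\supp c_F$ which preserves the charges, and this bijection does not depend on the projection.

\begin{proof}[Proof of Claim 2]
By \eqref{push}, each point of $\supp c_F$ is the image of a point of $\supp c_{F'}$. This proves everything except for the last assertion. Let $q_0$ be the projection which uses, in each block of $F$, the leftmost block of $F'$ contained in it. For any projection $q$ and any $z$ we have $q(z)\leq q_0(z)$ in each coordinate. Summing over $z\in\supp c_{F'}$ gives the same vector on both sides, since both maps are bijections onto $\supp c_F$. Hence $q=q_0$ on $\supp c_{F'}$.
\end{proof}

Next we assemble the local charges. A \emph{model} of $\mu$ is a list of at most $C$ pairs $(e_z,\gamma_z)$. Here $\gamma_z\in\pi_j(X,\mu(*))$, and $e_z$ consists either of one solution of $\Phi$ or of two adjacent solutions. We require that, for each frame $F_0=(S;B)$ of level $0$ with one block, there are elements $x_z\in e_z$ such that
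\begin{equation}\label{model}
c_{F_0}=\sum_z\gamma_z\,\delta_{x_z|_S}.
\end{equation}

\medskip
\noindent{\it Claim 3.} Every homomorphism $\mu:\Gamma\to X$ has a model.

\begin{proof}[Proof of Claim 3]
Let $n_i$ be the maximum of $|\supp c_F|$ over the frames of level $i$. This is a nondecreasing sequence in $\{0,\dots,C\}$, by Lemma~\ref{charge}(a). Hence $n_i=n_{i+1}=n_{i+2}$ for some $i\leq2C$. Fix a frame $F$ of level $i$ which attains this value.

Let $z\in\supp c_F$, and put $\gamma_z=c_F(z)$. By Claim~2, in each frame $F'$ of level $i+2$ which refines $F$, the point $z$ has a unique lift $z_{F'}\in\supp c_{F'}$, and this lift has charge $\gamma_z$. If another such frame $F''$ refines $F'$, then the projections take $z_{F''}$ to $z_{F'}$, because a composite of projections is a projection.

A \emph{trace} of $z$ is a column of $z_{F'}$, where $F'$ is any frame of level $i+1$ refining $F$. For a variable $v$, let $e_z(v)\subseteq\{0,1\}$ be the set of the values given to $v$ by the traces of $z$. It is not empty, since $F$ has a common refinement with a frame $(\{v\};B)$ of level $0$. We put
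\[
e_z=\prod_{v\in[n]}e_z(v).
\]

By Claim~1, any four traces of $z$ are restrictions of columns of a single point $z_{F''}$, where $F''=(S'';\dots)$ is of level $i+2$. These columns belong to $V_{S''}$, and they all agree outside one coordinate. This has two consequences. First, there is at most one variable $v$ with $|e_z(v)|=2$. Second, take an element of $e_z$ and a clause. The values of the at most three variables of the clause are given by three traces, and therefore they occur together in one column of some $z_{F''}$. So the clause is satisfied. Thus $e_z$ consists of one solution or of two adjacent solutions.

Finally, let $F_0=(S;B)$ be of level $0$, and let $F'$ be a common refinement of $F$ and $F_0$, of level $i+1$. Then $c_{F'}=\sum_z\gamma_z\delta_{z_{F'}}$. A projection to $F_0$ maps $z_{F'}$ to the restriction to $S$ of a trace of $z$, and this is the restriction of an element of $e_z$. Now \eqref{push} gives \eqref{model}.
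\end{proof}

We are ready to prove (2). A path as in (2) gives homomorphisms $\mu_0\sim\mu_1\sim\dots\sim\mu_d$ from $\Gamma$ to $X$, with $\mu_0=\lambda\circ\ev_{Nx}$ and $\mu_d=\lambda\circ\ev_{Ny}$. If $d=0$, we list this map twice. By Lemma~\ref{charge}(d), the single pair $(\{x\},[\lambda])$ is a model of the first map, and $(\{y\},[\lambda])$ is a model of the last one. Choose models of the other maps by Claim~3. Altogether, at most $Cd$ edges of the solution graph occur as sets $e_z$. Let $U$ be the set of solutions which can be reached from $x$ along these edges. It is enough to show that $y\in U$.

Each $e_z$ is either contained in $U$ or disjoint from it. Call $\sum_{e_z\subseteq U}\gamma_z$ the \emph{weight} of a model. Consider two consecutive maps $\mu\sim\mu'$. Their models involve at most $4C$ solutions. So there is a set $S$ of at most $4C=r_0$ variables, on which the restrictions of these solutions are all different. Take a common frame $(S;B)$ of level $0$. The two homomorphisms $\W_\Lambda(D_S)\to X$ which it defines are adjacent, so by Lemma~\ref{charge}(c) they have the same charge. By \eqref{model} and the choice of $S$,
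\[
\sum_z\gamma_z\,\delta_{x_z}=\sum_{z'}\gamma'_{z'}\,\delta_{x'_{z'}},
\]
as functions on the solutions of $\Phi$, where the groups are identified along the edge from $\mu(*)$ to $\mu'(*)$. Summing over $U$, we see that the two models have the same weight.

The first model has weight $[\lambda]\neq0$. Hence the last model has a nonzero weight as well, which means that $y\in U$. This proves (2). The final statement of the theorem follows from Proposition~\ref{sat}.
\end{proof}

\section{Consequences for a fixed target}

We first take $\theta$ to be the identity.

\begin{cor}\label{fixed}
Let $H$ be a finite graph, and assume that a component of some $\Hom(T,H)$ is not aspherical. Then:
\begin{enumerate}
\item $\Rec(H)$ is PSPACE-complete;
\item there are $\varepsilon>0$ and arbitrarily large graphs $G$, such that the 1-skeleton of $\Hom(G,H)$ has a component of diameter at least $2^{|V(G)|^\varepsilon}$.
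\end{enumerate}
\end{cor}

\begin{proof}
A path in $\Hom(G,H)$ can be guessed one vertex at a time, so $\Rec(H)$ is in PSPACE by Savitch's theorem. Hardness is given by Theorem~\ref{mainth}. For (2), apply both parts of that theorem to the formulas in the second statement of Proposition~\ref{sat}, and recall that $|V(G)|=O(n^r)$.
\end{proof}

\begin{rem}
It is asked in \cite[Question 4.1]{BLMNS} for which $H$ all components of all $\Hom(G,H)$ have polynomially bounded diameter. By (2), it is necessary that all of them are aspherical.
\end{rem}

If $T$ is a single vertex with a loop, then $G=\Gamma$ is reflexive, and $\Hom(T,H)=\Delta(H)$ for reflexive $H$. This gives the statement expected in \cite{LNS}.

\begin{cor}
If $H$ is a finite connected reflexive graph, and $\pi_j(\Delta(H))\neq0$ for some $j\geq2$, then $\Rec(H)$ is PSPACE-complete, even for reflexive $G$.
\end{cor}

Now let $T=K_2$. Then $G$ is bipartite, and $\Hom(K_2,H)$ is homotopy equivalent to the neighborhood complex $\N(H)$, see \cite{BK1}. If $H$ has no loops, the flip of $K_2$ acts freely on $\Hom(K_2,H)$.

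\begin{cor}\label{nbd}
Let $H$ be a finite graph without loops, such that $\N(H)$ is connected.
\begin{enumerate}
\item If $\pi_1(\N(H))$ is trivial, or has a nontrivial element of finite order, then $\Rec(H)$ is PSPACE-complete, even for bipartite $G$.
\item Let $n\geq4$, let $\N(H)$ be $(n-3)$-connected, and let $\theta:H\to K_n$ be a coloring. Then it is PSPACE-hard to distinguish the pairs $f,g$ which are connected in $\Hom(G,H)$ from those for which $\theta f,\theta g$ are not connected in $\Hom(G,K_n)$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) A finite aspherical complex has a torsion-free fundamental group, and it is contractible if this group is trivial. A finite contractible complex has no free involution, by the Lefschetz theorem. So $\Hom(K_2,H)$ is not aspherical.

(2) The connectivity assumption gives an equivariant map $S^{n-2}\to\Hom(K_2,H)$. Its composite with the map to $\Hom(K_2,K_n)\cong S^{n-2}$ commutes with the antipodal map, and therefore has odd degree. Hence Theorem~\ref{mainth} applies with $j=n-2$.
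\end{proof}

Thus recoloring is PSPACE-complete whenever Lov\'asz' connectivity bound shows that $\chi(H)\geq4$. We finish with two examples.
\begin{itemize}
\item The neighborhood complex of the Kneser graph $KG_{n,k}$ is $(n-2k-1)$-connected, \cite{Lov}. So $\Rec(KG_{n,k})$ is PSPACE-complete for $n\geq2k+2$. For $n\leq2k+1$ this graph has no 4-cycles, and the problem is in P by \cite{Wro}.
\item In almost all graphs on $n$ vertices, any three vertices have a common neighbor. Then $\N(H)$ has a complete 2-skeleton, and is simply connected. So $\Rec(H)$ is PSPACE-complete for almost all graphs $H$.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AFOTW} S. Avvakumov, M. Filakovsk\'y, J. Opr\v{s}al, G. Tasinato, U. Wagner, {\it Hardness of 4-colouring $G$-colourable graphs}, Proc. 57th ACM Symposium on Theory of Computing (2025), 72--83.

\bibitem{BK1} E. Babson, D. N. Kozlov, {\it Complexes of graph homomorphisms}, Israel J. Math. 152 (2006), 285--312.

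\bibitem{BK2} E. Babson, D. N. Kozlov, {\it Proof of the Lov\'asz conjecture}, Ann. of Math. 165 (2007), 965--1007.

\bibitem{BaKo} L. Barto, M. Kozik, {\it Combinatorial gap theorem and reductions between promise CSPs}, Proc. ACM-SIAM Symposium on Discrete Algorithms (2022).

\bibitem{Bjo} A. Bj\"orner, {\it Topological methods}, in: Handbook of Combinatorics, Elsevier, 1995, 1819--1872.

\bibitem{BC} P. Bonsma, L. Cereceda, {\it Finding paths between graph colourings: PSPACE-completeness and superpolynomial distances}, Theoret. Comput. Sci. 410 (2009), 5215--5226.

\bibitem{BLMNS} R. C. Brewster, J.-B. Lee, B. Moore, J. A. Noel, M. Siggers, {\it Graph homomorphism reconfiguration and frozen $H$-colourings}, J. Graph Theory 94 (2020), arXiv:1712.00200.

\bibitem{BMMN} R. C. Brewster, S. McGuinness, B. Moore, J. A. Noel, {\it A dichotomy theorem for circular colouring reconfiguration}, Theoret. Comput. Sci. 639 (2016), 1--13.

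\bibitem{CHJ} L. Cereceda, J. van den Heuvel, M. Johnson, {\it Finding paths between 3-colorings}, J. Graph Theory 67 (2011), 69--82.

\bibitem{CK} S. Lj. \v{C}uki\'c, D. N. Kozlov, {\it The homotopy type of complexes of graph homomorphisms between cycles}, Discrete Comput. Geom. 36 (2006), 313--329.

\bibitem{Doc} A. Dochtermann, {\it Hom complexes and homotopy theory in the category of graphs}, European J. Combin. 30 (2009), 490--509.

\bibitem{FIKNS} S. Fujii, Y. Iwamasa, K. Kimura, Y. Nozaki, A. Suzuki, {\it Homotopy types of Hom complexes of graph homomorphisms whose codomains are cycles}, preprint, 2024.

\bibitem{FKN} S. Fujii, K. Kimura, Y. Nozaki, {\it Homotopy types of Hom complexes of graph homomorphisms whose codomains are square-free}, preprint, 2024.

\bibitem{GKMP} P. Gopalan, Ph. G. Kolaitis, E. Maneva, C. H. Papadimitriou, {\it The connectivity of Boolean satisfiability: computational and structural dichotomies}, SIAM J. Comput. 38 (2009), 2330--2355.

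\bibitem{GRS} R. L. Graham, B. L. Rothschild, J. H. Spencer, {\it Ramsey Theory}, 2nd edition, Wiley, 1990.

\bibitem{KOWZ} A. Krokhin, J. Opr\v{s}al, M. Wrochna, S. \v{Z}ivn\'y, {\it Topology and adjunction in promise constraint satisfaction}, SIAM J. Comput. 52 (2023), 38--79.

\bibitem{LZ} B. Larose, L. Z\'adori, {\it Finite posets and topological spaces in locally finite varieties}, Algebra Universalis 52 (2005), 119--136.

\bibitem{LNS} J.-B. Lee, J. A. Noel, M. Siggers, {\it Reconfiguring graph homomorphisms on the sphere}, European J. Combin. 86 (2020), arXiv:1810.01111.

\bibitem{Lov} L. Lov\'asz, {\it Kneser's conjecture, chromatic number, and homotopy}, J. Combin. Theory Ser. A 25 (1978), 319--324.

\bibitem{Mat} T. Matsushita, {\it Hom complexes of graphs whose codomains are square-free}, arXiv:2412.19144.

\bibitem{Wro} M. Wrochna, {\it Homomorphism reconfiguration via homotopy}, SIAM J. Discrete Math. 34 (2020), 328--350.

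\end{thebibliography}

\end{document}
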